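# Symplectic structures on higher-dimensional formal loop spaces, and a conjecture of Gaitsgory and Rozenblyum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be an $n$-shifted symplectic derived Artin stack. For every $d\ge1$ we prove that the $d$-dimensional formal loop space of $X$ has a Tate cotangent complex and an exact $(n+1-d)$-shifted symplectic form, and that the arc space is Lagrangian in it. This settles the problem left open by Hennion, who constructed a symplectic form only on the auxiliary bubble space. For $d=1$ we prove the conjecture of Gaitsgory and Rozenblyum that the derived loop space of a smooth affine scheme is classical, and we extend it to non-affine targets.

## 1. Introduction

We work over a field $k$ of characteristic zero. All cdgas lie in cohomological degrees $\le0$. A *prestack* is a functor from cdgas to spaces, with size issues handled by universes as in [H1]. An *Artin stack* is a geometric derived stack locally of finite presentation over $k$ [TV].

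Fix $d\ge1$ and write $t=(t_1,\dots,t_d)$. Let $V_A=\operatorname{Spec}A[[t]]$, and let $U_A\subset V_A$ be the complement of $\{t=0\}$. Define prestacks
$$L^+X(A)=\operatorname{Map}(V_A,X),\qquad LX(A)=\operatorname{Map}(U_A,X),\qquad \hat LX=LX\times_{(LX)_{\rm dR}}(L^+X)_{\rm dR}.$$
Here $Y_{\rm dR}(A)=\operatorname{colim}_{\mathfrak n}Y(H^0A/\mathfrak n)$, where $\mathfrak n$ runs over the nilpotent ideals. The étale stackifications of these three prestacks are Hennion's $\mathcal L^d_V(X)$, $\mathcal L^d_U(X)$ and $\mathcal L^d(X)$. The last one is the formal loop space, generalising that of Kapranov and Vasserot [KV].

### Previous results

Hennion [H1] proved that, for affine $X$ of finite presentation, $LX$ and $\hat LX$ are ind-pro-affine and have Tate cotangent complexes. By gluing, he obtained an ind-pro structure and a determinantal anomaly on $\mathcal L^d(X)$ for finitely presented Deligne–Mumford stacks with algebraisable diagonal.

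For $n$-shifted symplectic $X$, his Theorem 2 says that an auxiliary *bubble space* is $(n-d)$-shifted symplectic. For affine $X$ he identifies this space with $L^+X\times_{LX}L^+X$. He presents the theorem as a first step towards showing that the loop space itself is symplectic, with this fibre product as a Lagrangian intersection. He leaves that problem open, because his integration procedure needs a pro-ind structure which the punctured disc is not known to have.

Bouaziz [B, §2.1] mentions the case $d=1$ for derived schemes as an example, without a proof of non-degeneracy. Pantev and Toën [PT] prove a related Lagrangian theorem for flat connections on the formal boundary of a variety. Heleodoro [He] proposes using Tate cotangent complexes to define symplectic structures on infinite-dimensional prestacks.

For $d=1$, Gaitsgory and Rozenblyum conjectured that $LZ$ is classical for every smooth affine scheme $Z$ [GR, Conjecture 9.2.10]. They proved this for algebraic groups. The conjecture is recalled in the introduction of [H1]. I know of no earlier solution of either problem.

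### New results

Tate prestacks, and symplectic and Lagrangian structures on them, are defined in §2.

**Theorem A.** *Let $X$ be an Artin stack and $d\ge1$.*

1. *The prestacks $L^+X$, $\hat LX$ and $LX$ are Tate.*
2. *A closed 2-form $\omega$ of degree $n$ on $X$ transgresses, by the residue, to a closed 2-form $\omega_L$ of degree $n+1-d$ on $LX$. This form is exact: $\omega_L\simeq\delta\lambda$ for a 1-form $\lambda$ equipped with a trivialisation on $L^+X$. These data are natural in $(X,\omega)$.*
3. *If $\omega$ is symplectic, then $\omega_L$ is symplectic on both $LX$ and $\hat LX$, and $L^+X$ is Lagrangian in both. In particular, $L^+X\times_{LX}L^+X$ is an $(n-d)$-shifted symplectic Lagrangian intersection.*
4. *If $X$ is symplectic and affine of finite presentation, then Hennion's ind-pro-stacks $\underline{\mathcal L}^d_U(X)$ and $\underline{\mathcal L}^d(X)$ are $(n+1-d)$-shifted symplectic Tate stacks in the sense of [H1, §2.2].*

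The forms descend to the stackifications, where the Tate and non-degeneracy conditions hold étale locally at every point (Lemma 2.1). For non-affine $X$, the word "Tate" refers to the intrinsic cotangent complex. We do not claim a presentation as an ind-pro-object in Artin stacks, and we do not compare the form on the fibre product with Hennion's bubble form.

The form $\omega$ need not be exact. For example, take $X=BG$ with $G$ reductive. The prestack of $G$-torsors on the punctured $d$-disc is then exact $(3-d)$-shifted symplectic, and for $d=1$ the local Hecke stack is $1$-shifted symplectic. Also, part 1 and the determinant of [H2] give a determinantal anomaly on $LX$ for every Artin stack.

Following [GR], call a prestack *classical* if it is left Kan extended from discrete rings. Call a stack *classical as a stack* if it is the stackification of such a prestack. Each class is closed under colimits in its ambient category.

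**Theorem B.** *Let $d=1$.*

1. *For every smooth affine scheme $Z$, both $LZ$ and $\hat LZ$ are filtered colimits, in prestacks, of classical affine schemes. Thus Conjecture 9.2.10 of [GR] holds.*
2. *For every smooth quasi-projective scheme $X$, the prestack $LX$ is classical.*
3. *For every smooth Artin stack $X$, the formal loop space $\mathcal L^1(X)$ is classical as a stack.*

Theorem A follows the pattern of the transgression theorem of [PTVV] and of Calaque's version with boundary [C]. We avoid Hennion's obstruction by taking residues of series whose coefficients are differential forms. Theorem B uses a derived version of Drinfeld's structure theorem for loop spaces [D, §6], which [GR] cite as evidence for their conjecture. We prove the version we need.

## 2. Forms and Tate prestacks

Write $|K|$ for the underlying space $\Omega^\infty K$ of a complex or spectrum $K$.

### 2.1. Forms

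For a strict cdga $R$, let $\Omega^\bullet_R=\bigoplus_p\Omega^p_R[-p]$ be its de Rham algebra, with de Rham differential $\delta$. It is a *graded mixed algebra*: a weight-graded commutative dg algebra with a square-zero derivation of weight 1 and degree 1 that anticommutes with the internal differential. Any dg algebra map from $R$ to the weight-zero part of a graded mixed algebra extends uniquely to $\Omega_R^\bullet$.

Fix a functorial cofibrant replacement $\widetilde R\to R$, and put
$$\mathrm{DR}(R)=\prod_p\Omega^p_{\widetilde R}[-p],$$
with total differential $D$ and Hodge filtration $F^\bullet$. If $R$ is cofibrant, we may use $R$ in place of $\widetilde R$. For a prestack $Y$, define $F^p\mathrm{DR}(Y)$ by taking the limit over all $\operatorname{Spec}R\to Y$.

A *closed $p$-form of degree $m$* is a point of $|F^p\mathrm{DR}(Y)[m+p]|$. A *$p$-form of degree $m$* is a point of $|\mathrm{gr}^p\mathrm{DR}(Y)[m+p]|$. Both satisfy étale descent, and on an Artin stack $p$-forms are sections of $\wedge^p\mathbb L[m]$ [PTVV, Propositions 1.11 and 1.14]. The connecting map of $F^2\to F^1\to\mathrm{gr}^1$ sends a 1-form $\lambda$ to a closed 2-form $\delta\lambda$ of the same degree.

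### 2.2. Tate modules as functors

Let $\mathcal M_A$ be the stable $\infty$-category of cohomologically bounded above $A$-modules. Among exact functors from $\mathcal M_A$ to spectra, let $\mathcal T_A$ be the thick subcategory generated by
$$\mathsf P(M)=\prod_{\mathbb N}M,\qquad \mathsf S(M)=\bigoplus_{\mathbb N}M .$$

A *pairing of degree $m$* between exact functors $F$ and $G$ is a natural map of spectra
$$F(M)\otimes G(N)\to M\otimes_AN[m].$$
Equivalently, it is a map $G\to F^\vee[m]$, where $F^\vee(N)=\operatorname{Nat}(F,-\otimes_AN)$. This is the formula of Auslander–Gruson–Jensen duality. The pairing is *perfect* if $G\to F^\vee[m]$ is an equivalence.

We have $\mathsf P=\operatorname{Hom}(A^{\oplus\mathbb N},-)$ and $\mathsf S=\bigoplus\operatorname{Hom}(A,-)$. By Yoneda's lemma, the *standard pairing* $((x_i),(y_i))\mapsto\sum x_i\otimes y_i$ therefore identifies $\mathsf P^\vee$ with $\mathsf S$, and $\mathsf S^\vee$ with $\mathsf P$. Hence $(-)^\vee$ is an involutive anti-equivalence of $\mathcal T_A$, and on $\mathcal T_A$ perfectness is symmetric in $F$ and $G$.

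This is the usual duality of Tate modules [H2]. Indeed, sending a pro-object $\mathbb L=(L_i)$ to $\operatorname{colim}_i\operatorname{Hom}(L_i,-)$ embeds $\operatorname{Pro}(\mathcal M_A)^{\rm op}$ fully faithfully in exact functors. The functors $\mathsf P$ and $\mathsf S$ come from the ind-perfect module $A^{\oplus\mathbb N}$ and the pro-perfect module $(A^r)_r$. So every $F\in\mathcal T_A$ is corepresented by a unique Tate module $\mathbb L$, and $F^\vee(N)=\lim_iL_i\otimes_AN$ is corepresented by its Tate dual. A pairing of $F$ with itself is a section of $\mathbb L\otimes\mathbb L[m]$, and it is perfect exactly when $\mathbb L^\vee\to\mathbb L[m]$ is an equivalence.

An exact functor is recovered from its underlying spaces on connective modules:
$$F(M)=\operatorname{colim}_{i\gg0}\big(\Sigma^\infty|F(M[i])|\big)[-i].\tag{1}$$
The same holds for pairings. A natural map $|F(M)|\times|G(N)|\to|M\otimes_AN[m]|$ on connective modules factors canonically through the smash product, because its target is contractible when $M=0$ or $N=0$. Applying (1) in both variables gives a pairing. This construction is left inverse to passing to underlying spaces, and it carries homotopies to homotopies.

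### 2.3. Symplectic and Lagrangian structures

For $y\in Y(A)$ and a connective module $M$, let $\operatorname{Der}_y(M)$ be the fibre of $Y(A\oplus M)\to Y(A)$ over $y$. We call $Y$ a *Tate prestack* if the following hold for all $A$ and $y$.

* There is $T_y\in\mathcal T_A$ with $\operatorname{Der}_y=|T_y(-)|$. It is unique by (1).
* For every $A\to A'$, with $y'$ the image of $y$, the natural map $T_y(M)\to T_{y'}(M)$ is an equivalence for $M\in\mathcal M_{A'}$.

Such a $Y$ has a pro-cotangent complex, and this complex is a Tate module.

Let $B=A\oplus M\oplus N$. The tautological derivation $B\to M\oplus N$ induces an algebra map $\Omega_{\widetilde B}^\bullet\to\operatorname{Sym}_A((M\oplus N)[-1])$. Its $M\otimes N$ component in weight two is the *contraction* $c:\wedge^2\mathbb L_B\to M\otimes_AN$. A 2-form of degree $m$ on a Tate prestack thus gives
$$\operatorname{Der}_y(M)\times\operatorname{Der}_y(N)\to Y(B)\to|\wedge^2\mathbb L_B[m]|\xrightarrow{c}|M\otimes_AN[m]|,$$
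and hence a pairing of $T_y$ with itself. A closed 2-form is *symplectic* if this pairing is perfect for all $A$ and $y$.

Let $W\to Y$ be a map of Tate prestacks, with $Y$ symplectic and with a null-homotopy of the pulled-back closed form. At a point of $W$, put $T_{W/Y}=\operatorname{fib}(T_W\to T_Y)$. The pairing restricted to $T_W\otimes T_{W/Y}$ is null in two ways. Their difference is a *relative pairing* of degree $m-1$. We call $W\to Y$ *Lagrangian* if the relative pairing is always perfect. For Artin stacks these are the definitions of [PTVV].

**Lemma 2.1.** *Let $Y$ be a Tate prestack and $Y^\sharp$ its étale stackification. Then $Y$ and $Y^\sharp$ have the same forms and closed forms, and the same functor $\operatorname{Der}_y$ at each point $y$ of $Y$. Every point of $Y^\sharp$ comes étale locally from $Y$.*

*Proof.* Only the assertion about derivations needs an argument. The étale algebras over $A\oplus M$ are the algebras $A'\oplus(A'\otimes_AM)$ with $A'$ étale over $A$. Sheafification commutes with finite limits and with restriction to small étale sites. So the derivations of $Y^\sharp$ are obtained by sheafifying
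$$A'\mapsto|T_y(A'\otimes_AM)|.$$
But $A'\mapsto F(A'\otimes_AM)$ is already a sheaf of spectra for $F=\mathsf P$ and $F=\mathsf S$, by quasi-coherent descent. The same then holds for every $F\in\mathcal T_A$. ∎

**Lemma 2.2.** *If $W_1,W_2\to Y$ are Lagrangian and $Y$ is $m$-shifted symplectic, then $H=W_1\times_YW_2$ is an $(m-1)$-shifted symplectic Tate prestack.*

*Proof.* This is the argument of [PTVV, Theorem 2.9]. We have $T_H=T_{W_1}\times_{T_Y}T_{W_2}$, so $H$ is Tate. The difference of the two null-homotopies is a closed 2-form of degree $m-1$ on $H$. Its pairing, the two relative pairings and the pairing of $Y$ give, with the usual signs, a map of fibre sequences
$$\begin{array}{ccccc}
T_H&\to&T_{W_1}\oplus T_{W_2}&\to&T_Y\\
\downarrow&&\downarrow&&\downarrow\\
T_H^\vee[m-1]&\to&(T_{W_1/Y}^\vee\oplus T_{W_2/Y}^\vee)[m-1]&\to&T_Y^\vee[m].
\end{array}$$
The second and third vertical maps are equivalences, so the first is too. ∎

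## 3. Residues and duality

For a complex $M$ and $I\subset[d]=\{1,\dots,d\}$, put
$$M_I=M[[t]][t_i^{-1}:i\in I],$$
formed degreewise. This functor is exact, and multiplication of series gives maps $\mu:M_I\otimes_{A_I}N_I\to(M\otimes_AN)_I$. Form the Čech complexes
$$C(M)=\bigoplus_{I\neq\emptyset}M_I[1-\#I],\qquad C^!(M)=\bigoplus_IM_I[-\#I].$$
The first computes $\lim_{I\ne\emptyset}M_I$. There is a fibre sequence
$$M[[t]]\to C(M)\to C^!(M)[1].\tag{2}$$

Let $\operatorname{res}:M_{[d]}\to M$ be the coefficient of $(t_1\cdots t_d)^{-1}$. It vanishes on $M_I$ for $I\ne[d]$. So it defines a chain map $C^!(M)\to M[-d]$, and through (2) a map $C(M)\to M[1-d]$. We denote both by $\operatorname{res}$.

Put $M^-=(t_1\cdots t_d)^{-1}M[t_1^{-1},\dots,t_d^{-1}]$.

**Lemma 3.1.** *The inclusions $M^-[-d]\to C^!(M)$ and $M[[t]]\oplus M^-[1-d]\to C(M)$ are quasi-isomorphisms.*

*Proof.* Write $M_I=\bigoplus_{J\subset I}M^{(J)}$, where $M^{(J)}\subset M_J$ consists of the series all of whose monomials have negative exponents exactly in the positions $J$. This decomposes $C^!(M)$. The summand for $J$ is the total complex of a constant cube indexed by $J\subset I\subset[d]$, so it is acyclic unless $J=[d]$. Since poles are bounded, $M^{([d])}=M^-$. The second assertion follows from (2). ∎

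As functors of $M$, we have $M[[t]]\cong\mathsf P(M)$ and $M^-\cong\mathsf S(M)$. The residue of a product is the standard pairing between them.

The schemes $\operatorname{Spec}A_I$, for $I\neq\emptyset$, are the intersections in the standard affine cover of $U_A$. For $E\in\operatorname{Perf}(U_A)$, let $E(I)$ be its module of sections on $\operatorname{Spec}A_I$, and put
$$T_E(M)=\lim_{I\ne\emptyset}E(I)\otimes_{A_I}M_I.$$
For $E\in\operatorname{Perf}(V_A)$, put
$$T^+_E(M)=E\otimes_{A[[t]]}M[[t]],\qquad T^!_E(M)=E\otimes_{A[[t]]}C^!(M).$$
Then $T^!_E=\operatorname{fib}(T_E^+\to T_{E|U_A})$.

**Proposition 3.2.** *These three functors belong to $\mathcal T_A$. Moreover, the following pairings, given by evaluation, multiplication and residue, are perfect:*

(a) $\;T_E(M)\otimes T_{E^\vee}(N)\to C(M\otimes_AN)\to M\otimes_AN[1-d]$, *for $E\in\operatorname{Perf}(U_A)$;*

(b) $\;T^+_E(M)\otimes T^!_{E^\vee}(N)\to C^!(M\otimes_AN)\to M\otimes_AN[-d]$, *for $E\in\operatorname{Perf}(V_A)$.*

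*Proof.* The three functors depend exactly on $E$. The maps $T_{E^\vee}\to(T_E)^\vee[1-d]$ and $T^!_{E^\vee}\to(T_E^+)^\vee[-d]$ are natural in $E$. So each assertion holds for a thick subcategory of objects $E$.

The structure sheaf generates $\operatorname{Perf}(V_A)$ as a thick subcategory. The same is true on $U_A$. Indeed, $\Gamma(U_A,-)$ preserves colimits, being a finite Čech limit. It is conservative, because pushforward along $U_A\subset V_A$ is fully faithful. Thus $\mathcal O$ is a compact generator and all perfect complexes are compact. The compact objects form the thick subcategory generated by any compact generator [N].

It remains to treat $E=\mathcal O$. By Lemma 3.1,
$$T^+_{\mathcal O}=\mathsf P,\qquad T^!_{\mathcal O}=\mathsf S[-d],\qquad T_{\mathcal O}=\mathsf P\oplus\mathsf S[1-d].$$
Pairing (b) is the standard pairing. Pairing (a) vanishes on $\mathsf P\otimes\mathsf P$, and on each of the two mixed summands it is the standard pairing up to sign. Its adjoint is therefore a triangular matrix with invertible diagonal entries. ∎

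## 4. The closed form and its primitive

This section proves Theorem A(2).

Let $B$ be a cofibrant cdga. Give
$$W_I=\bigoplus_p(\Omega_B^p)_I[-p]$$
the coefficientwise differentials. It is a graded mixed algebra with weight-zero part $B_I$. Adjoin an element $\epsilon$ of weight 1 and degree 1, standing for $dt_1$, and give $W_I\oplus\epsilon W_I$ the mixed differential $\delta+\epsilon\partial_1$, where $\partial_1=\partial/\partial t_1$.

By the universal property, $\widetilde{B_I}\to B_I$ extends to a map of graded mixed algebras
$$\kappa_I+\epsilon\kappa'_I:\ \Omega^\bullet_{\widetilde{B_I}}\to W_I\oplus\epsilon W_I.$$
It is strictly natural in $B$ and $I$. The map $\kappa_I$ preserves weight, and $\kappa'_I$ lowers it by one. Compatibility with the differentials says
$$D\kappa_I=\kappa_ID,\qquad D\kappa_I'+\kappa_I'D=\partial_1\kappa_I.\tag{3}$$

Define maps $\mathrm{DR}(B_{[d]})\to\mathrm{DR}(B)$, weight by weight, by
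$$\rho=\operatorname{res}\circ\,\kappa_{[d]},\qquad h=-\operatorname{res}\circ\,t_1\kappa'_{[d]}.$$
Every series $s$ satisfies $\operatorname{res}(t_1\partial_1s)=-\operatorname{res}(s)$. So (3) gives
$$\rho=Dh+hD,\qquad \rho(F^2)\subset F^2,\qquad h(F^2)\subset F^1.\tag{4}$$
For $I\ne[d]$, both $\rho$ and $h$ vanish on the image of $\mathrm{DR}(B_I)$, because the series involved have no pole in $t_i$ for $i\notin I$.

Let $\mathrm{DR}^!(B)=\bigoplus_I\mathrm{DR}(B_I)[-\#I]$ be the total complex of the cube. Extend $\rho$ and $h$ by zero on the summands with $I\neq[d]$. By the vanishing just noted and by (4), we obtain a chain map
$$\rho:F^2\mathrm{DR}^!(B)\to F^2\mathrm{DR}(B)[-d]$$
and a null-homotopy of its composite to $F^1\mathrm{DR}(B)[-d]$. Since $\operatorname{fib}(F^2\to F^1)=\mathrm{gr}^1[-1]$, this is a factorisation of $\rho[1]$ as
$$F^2\mathrm{DR}^!(B)[1]\longrightarrow\mathrm{gr}^1\mathrm{DR}(B)[-d]\xrightarrow{\ \delta\ }F^2\mathrm{DR}(B)[1-d].\tag{5}$$
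By Zariski descent there is also a fibre sequence
$$F^2\mathrm{DR}(V_B)\to F^2\mathrm{DR}(U_B)\to F^2\mathrm{DR}^!(B)[1].\tag{6}$$
All these functors preserve quasi-isomorphisms between cofibrant cdgas. So (5) and (6) are natural on the $\infty$-category of cdgas.

Now let $\omega$ be a closed 2-form of degree $n$ on $X$. A point $x\in LX(B)$ gives $x^*\omega\in|F^2\mathrm{DR}(U_B)[n+2]|$. Apply the second map of (6), then the two maps of (5). We obtain a 1-form $\lambda(x)$ and a closed 2-form $\omega_L(x)\simeq\delta\lambda(x)$ on $\operatorname{Spec}B$, both of degree $n+1-d$.

These are natural in $(B,x)$, so they define forms $\lambda$ and $\omega_L$ on $LX$. The composite in (6) is canonically null, and this trivialises $\lambda$, hence $\omega_L$, on $L^+X$. Naturality in $(X,\omega)$ is clear from the construction. ∎

**Example.** For $d=1$ and $(X,\omega)=(\mathbb A^2,\delta p\,\delta q)$, the formulas give
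$$\omega_L=\sum_{i+j=-1}\delta p_i\,\delta q_j,\qquad \lambda=\sum_{i+j=-1}(j\,q_j\,\delta p_i-i\,p_i\,\delta q_j).$$

## 5. The rest of Theorem A

### 5.1. Tangent complexes: part 1

Let $x\in LX(A)$, and let $E=x^*\mathbb T_X$, a perfect complex on $U_A$. Zariski descent gives
$$LX(A\oplus M)=\lim_{I\ne\emptyset}X(A_I\oplus M_I).$$
The universal property of $\mathbb L_X$ then gives $\operatorname{Der}_x(M)=|T_E(M)|$. This is compatible with base change: if $M$ is an $A'$-module, then
$$(E(I)\otimes_{A_I}A'_I)\otimes_{A'_I}M_I=E(I)\otimes_{A_I}M_I.$$
By Proposition 3.2, $LX$ is Tate, with $T_x=T_E$.

In the same way $L^+X$ is Tate, with $T_x=T_E^+$. The relative tangent functor of $L^+X\to LX$ is $T^!_E$.

For any prestack $Y$, the map $Y_{\rm dR}(A\oplus M)\to Y_{\rm dR}(A)$ is an equivalence, because the nilpotent ideals containing $H^0M$ are cofinal. So $\hat LX\to LX$ induces equivalences on all the functors $\operatorname{Der}_x$. This proves part 1, and it reduces part 3 to the case of $LX$.

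### 5.2. Non-degeneracy: part 3

**Proposition 5.1.** *Let $\omega^\flat:E\to E^\vee[n]$ be the map induced by $\omega$. At a point of $LX$, the pairing of $\omega_L$ is pairing 3.2(a) composed with $\omega^\flat$. At a point of $L^+X$, the relative pairing is pairing 3.2(b) composed with $\omega^\flat$. Both statements hold up to sign.*

*Proof.* Take a cofibrant $A$ and cofibrant connective modules $M,N$. Let $B$ be the functorial cofibrant replacement of $A\oplus M\oplus N$, with its contraction $c:\Omega_B^2\to M\otimes_AN$. Then $\widetilde{B_I}$ is a cofibrant model of $A_I\oplus M_I\oplus N_I$, and it has its own contraction $c^I$, with values in $M_I\otimes_{A_I}N_I$.

Write $c_I$ for $c$ applied coefficientwise. We claim that there is a strict equality
$$c_I\circ\kappa_I=\mu\circ c^I:\ \Omega^2_{\widetilde{B_I}}\to(M\otimes_AN)_I.\tag{7}$$
Each side is the $M\otimes N$ component of an algebra map
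$$\Omega^\bullet_{\widetilde{B_I}}\to\bigoplus_p\big(\operatorname{Sym}^p_A((M\oplus N)[-1])\big)_I.$$
If $b\in\widetilde{B_I}$ has image $(a,\xi,\eta)\in A_I\oplus M_I\oplus N_I$, both algebra maps send $b$ to $a$ and $\delta b$ to $(\xi,\eta)$. They agree on generators, which proves (7). The equality is natural in $M$, $N$ and $I$, including $I=\emptyset$.

A pair $(v,w)\in|T_x(M)|\times|T_x(N)|$ is an extension $x':U_B\to X$ of $x$. On $\operatorname{Spec}B_I$, the composites of $x'^*\mathbb L_X\to\mathbb L_{B_I}$ with the two tautological derivations are $v$ and $w$. Hence $c^I(x'^*\omega)=\omega(v,w)$ there.

Take the limit of (7) over $I\ne\emptyset$ and apply the residue. Since the residue is natural in the coefficient complex, we get
$$c(\omega_L(x'))=\operatorname{res}\mu\big(\omega(v,w)\big),$$
naturally in $M$ and $N$. By §2.2, this identifies the pairings and proves the first statement.

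Now suppose $x\in L^+X(A)$. Because (7) holds on the whole cube, the maps $c_I\kappa_I$ give a morphism from the weight-two graded piece of (6) to the sequence (2) for $M\otimes_AN$, shifted by $[-2]$. So the pairing on $T_E^+(M)\otimes T_E^+(N)$ factors through
$$(M\otimes_AN)[[t]][n]\to C(M\otimes_AN)[n]\to C^!(M\otimes_AN)[n+1],$$
and its null-homotopy is the canonical null-homotopy of this composite. The relative pairing is therefore the residue of the map induced on horizontal fibres by the square
$$\begin{array}{ccc}
T_E^+(M)\otimes T_E^+(N)&\to&T_E^+(M)\otimes T_{E|U_A}(N)\\
\downarrow&&\downarrow\\
(M\otimes_AN)[[t]][n]&\to&C(M\otimes_AN)[n].
\end{array}$$
This is pairing 3.2(b) composed with $\omega^\flat$. ∎

If $\omega$ is symplectic, then $\omega^\flat$ is an equivalence. Propositions 3.2 and 5.1 show that $\omega_L$ is symplectic and that $L^+X$ is Lagrangian. Lemma 2.2 completes part 3.

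### 5.3. Hennion's ind-pro-stacks: part 4

Derived affine schemes are exactly the pro-objects in finitely presented ones. Hence
$$\operatorname{Ind}\operatorname{Pro}(\mathrm{dAff}^{\rm fp})=\operatorname{Ind}(\mathrm{dAff}),$$
and this category embeds fully faithfully in prestacks. For affine $X$ of finite presentation, Hennion's two ind-pro-stacks lie in this category and represent $LX$ and $\hat LX$ [H1, §3.3]. Write either of them as
$$Y=\operatorname{colim}_\alpha\operatorname{Spec}A_\alpha,\qquad A_\alpha=\operatorname{colim}_\beta A_{\alpha\beta},$$
with each $A_{\alpha\beta}$ finitely presented. We compare his definitions with ours.

His ind-perfect complexes on the $\alpha$-th pro-scheme are the $A_\alpha$-modules. His cotangent complex there is the pro-module $(\mathbb L_{A_{\alpha'}}\otimes_{A_{\alpha'}}A_\alpha)_{\alpha'\ge\alpha}$. It corepresents our functor $\operatorname{Der}$, because filtered colimits commute with fibres.

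His $p$-forms of degree $m$ are the points of
$$\lim_\alpha\operatorname{colim}_\beta|\wedge^p\mathbb L_{A_{\alpha\beta}}[m]|=\lim_\alpha|\wedge^p\mathbb L_{A_\alpha}[m]|,$$
so they agree with ours. The section of $\mathbb L\otimes\mathbb L[m]$ that he attaches to a 2-form corresponds, by Yoneda's lemma, to contraction with that form. By §2.2, the two notions of non-degeneracy agree.

His closed forms require more, because they must be defined at a finite stage $\beta$ for each $\alpha$. Exactness supplies this. The form $\lambda$ is a 1-form in his sense, so applying $\delta$ at the finite stages gives a closed 2-form in his sense. Its underlying 2-form is that of $\omega_L$, which is non-degenerate. This proves Theorem A. ∎

## 6. Proof of Theorem B

Now $d=1$, so $LX(A)=X(A((t)))$.

Call a map of cdgas a *thickening* if it is surjective on $H^0$ with nilpotent kernel. If $B\to R$ is a thickening, so is $B((t))\to R((t))$. We use the infinitesimal lifting property:

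> $(*)$ If $T\to X$ is a smooth morphism of Artin stacks and $C\to C'$ is a thickening, then $T(C)\to T(C')\times_{X(C')}X(C)$ is surjective on $\pi_0$.

This is the standard consequence of obstruction theory along Postnikov towers and powers of the kernel [TV]. It rests on the vanishing of $\operatorname{Ext}^{>0}(\mathbb L_{T/X},M)$ for connective modules $M$ on affine schemes.

Write $R/\!/(a_j)$ for the Koszul algebra obtained by freely killing the elements $a_j$. Up to equivalence it depends only on their classes in $H^0R$. Call a cdga *elementary* if it is equivalent to
$$\big(Q/\!/(a_1,\dots,a_s)\big)\otimes_kQ',$$
where $Q$ is a polynomial ring in finitely many variables and $Q'$ is any polynomial ring. Killing finitely many elements of an elementary cdga gives another elementary cdga, since those elements involve only finitely many variables.

### 6.1. Three lemmas

**Lemma 6.1.** *Every smooth affine scheme is a retract of a scheme*
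$$Z=\{f(u,v)=0\}\subset\mathbb A^e\times\mathbb A^c,\qquad f=(f^1,\dots,f^c),$$
*such that $\partial f/\partial v$ is the identity matrix modulo $(f)$.*

*Proof.* Every smooth affine scheme is a retract of a standard smooth one [St, Tag 07CH]. So we may start with equations $f$ for which $\partial f/\partial v$ is invertible modulo $\mathfrak a=(f)$. Let $\sigma$ be a polynomial matrix inverse to it modulo $\mathfrak a$, and put $g=\sigma f$. Then
$$\partial g/\partial v\equiv1\pmod{\mathfrak a},\qquad \mathfrak a=(g)+\mathfrak a^2.$$
By Nakayama's lemma there is $h\in1+\mathfrak a$ with $h\mathfrak a\subset(g)$. Add a variable $v^0$ and the equation
$$g^0=v^0h-1-v^0\sum_{j=1}^c\frac{\partial h}{\partial v^j}\,g^j.$$
Then $(g^0,g)=(v^0h-1,g)=(v^0-1,\mathfrak a)$, so these equations define the same scheme. Their Jacobian with respect to $(v^0,v)$ is the identity modulo this ideal. ∎

Fix $Z$ as in Lemma 6.1, and write
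$$\partial f/\partial v=1+\sum_af^aG_a$$
with polynomial matrices $G_a$. Let $\Delta\ge1$ bound the degrees of $f$ and of the $G_a$.

For $N\ge0$, let $P_N=k[x_i:i\ge-N]$, where $x_i=(u_i,v_i)$ is a vector of $e+c$ variables. Put $x(t)=\sum x_it^i$, and write $f(x(t))=\sum_j\varphi_jt^j$ with $\varphi_j\in P_N^c$. For $\ell\ge N\Delta$, set
$$R_{N,\ell}=P_N/\!/(\varphi_j)_{j\ge-\ell}.$$

We have $L\mathbb A^{e+c}=\operatorname{colim}_N\operatorname{Spec}P_N$, and similarly for $L\mathbb A^c$. The scheme $Z$ is the derived fibre of $f$, because $f$ is smooth along $Z$. Both $L$ and filtered colimits preserve fibre products. Therefore
$$LZ=\operatorname{colim}_{N,\ell}\operatorname{Spec}R_{N,\ell}.\tag{8}$$

The next lemma is the derived version of Drinfeld's theorem that we need.

**Lemma 6.2.** *The cdga $R_{N,\ell}$ is elementary.*

*Proof.* We impose the equations in three groups.

*The equations with $|j|\le\ell$.* The coefficient $\varphi_j$ involves only the $x_i$ with $i\le j+\ell$. So imposing these equations gives $K[u_i,v_i:i>2\ell]$, where
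$$K=k[x_i:-N\le i\le2\ell]/\!/(\varphi_j)_{|j|\le\ell}.$$
Let $\bar P=H^0(K)[u_i,v_i:i>2\ell]$. Over $\bar P$, the series $f(x(t))$ is divisible by $t^{\ell+1}$, and each $G_a(x(t))$ has a pole of order at most $\ell$. Hence
$$\frac{\partial f}{\partial v}(x(t))\in1+t\operatorname{Mat}_c(\bar P[[t]]).\tag{9}$$

*The equations with $j>2\ell$.* For $i,j>2\ell$, the matrix $\partial\varphi_j/\partial v_i$ over $\bar P$ is the coefficient of $t^{j-i}$ in (9). It is the identity for $i=j$ and zero for $i>j$. Since $k$ has characteristic zero, it follows that in $\bar P$
$$\varphi_j=v_j+\big(\text{a polynomial over }H^0K\text{ in the }u_i\text{ and in the }v_i\text{ with }i<j\big).$$
Consider the map of $K$-algebras
$$K[u_i,w_i:i>2\ell]\to K[u_i,v_i:i>2\ell],\qquad u_i\mapsto u_i,\quad w_j\mapsto\varphi_j.$$
On $H^0$ it is a triangular change of variables, hence an isomorphism. On both sides the cohomology is obtained from $H^0$ by tensoring with $H^*K$ over $H^0K$. So the map is a quasi-isomorphism. Killing all $\varphi_j$ with $j>2\ell$ therefore gives $K[u_i:i>2\ell]$, which is elementary.

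*The equations with $\ell<j\le2\ell$.* There are finitely many of these, so the result remains elementary. ∎

**Lemma 6.3.** *Every elementary cdga $R$ admits a thickening $B\to R$ with $B$ discrete.*

This is a form of the fact that formal completions of Noetherian schemes are classical, proved in [GR]. Here is a direct proof.

*Proof.* We may tensor with $Q'$ at the end, so assume $R=K_1$, where
$$K_r=Q/\!/(a_1^r,\dots,a_s^r).$$
These cdgas form a tower of $Q$-algebras, concentrated in degrees $[-s,0]$. Because $Q$ is Noetherian, the tower $H^{-j}(K_r)$ is pro-zero for each $j>0$. That is, for each $r$ there is $r'\ge r$ such that $K_{r'}\to K_r$ is zero on $H^{-j}$ [Ha, Lemma 2.5].

Let $\tau_jK_r$ be the truncation of $K_r$ to degrees $[-j,0]$. The group $H^{-j}(K_r)$, placed in degree $-j$, is a dg ideal of $\tau_jK_r$. The quotient by this ideal maps quasi-isomorphically to $\tau_{j-1}K_r$.

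For $r'$ as above, the map $\tau_jK_{r'}\to\tau_jK_r$ kills the ideal $H^{-j}(K_{r'})$. It therefore yields a morphism
$$\tau_{j-1}K_{r'}\to\tau_jK_r$$
in the $\infty$-category of $Q$-algebras. Composing such morphisms for $j=s,\dots,1$ gives, for some $r$, a $Q$-algebra map
$$Q/(a_1^r,\dots,a_s^r)=\tau_0K_r\longrightarrow\tau_sK_1=R.$$
On $H^0$ it is the quotient map onto $Q/(a_1,\dots,a_s)$, whose kernel is nilpotent. ∎

### 6.2. Smooth affine schemes: part 1

Ind-objects in classical affine schemes form a full subcategory of prestacks that is closed under retracts. So we may take $Z$ as in Lemma 6.1.

Let $S=\operatorname{Spec}R$ be a term of (8). Lemmas 6.2 and 6.3 give a thickening $B\to R$ with $B$ discrete. Apply $(*)$ to $Z\to\operatorname{Spec}k$ and $B((t))\to R((t))$. It shows that $S\to LZ$ factors through $\operatorname{Spec}B$.

The map $\operatorname{Spec}B\to LZ$ factors through a later term $S'$ of (8). Since $B$ is discrete, it factors through the classical truncation $S'^{\rm cl}$. After enlarging $S'$, the composite $S\to S'^{\rm cl}\to S'$ is homotopic to the transition map, because the two agree in the filtered colimit.

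The index set of (8) is countable. So we can choose a cofinal sequence $(S_i)$ whose transition maps factor as
$$S_1\to S_2^{\rm cl}\to S_2\to S_3^{\rm cl}\to S_3\to\cdots.$$
Thus $LZ=\operatorname{colim}_iS_i^{\rm cl}$, which proves the conjecture.

The space $\hat LZ(A)$ is the union of those components of $LZ(A)$ on which the polar coefficients are nilpotent in $H^0A$. The subfunctor of nilpotent elements of $\mathbb A^1$ is $\operatorname{colim}_r\operatorname{Spec}k[a]/(a^r)$. Indeed, the fibre of this colimit over a nilpotent element $a$ of $A$ is $|A[a^{-1}][-1]|$, which is contractible. Hence
$$\hat LZ=\operatorname{colim}_{N,\ell,r}\operatorname{Spec}\big(R_{N,\ell}/\!/(x_i^r)_{-N\le i<0}\big),$$
with powers taken componentwise.

These cdgas are elementary. A lift of a loop along a thickening still has nilpotent polar coefficients. So the same argument applies to $\hat LZ$.

### 6.3. Quasi-projective schemes: part 2

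By Jouanolou's theorem [J], there is a torsor $Z\to X$ under a vector bundle with $Z$ affine. All terms of its Čech nerve $Z_\bullet$ are smooth affine schemes.

Such a torsor becomes trivial on every derived affine scheme, so $LZ(A)\to LX(A)$ is surjective on $\pi_0$. Since $L$ preserves fibre products, $LX$ is the colimit of $LZ_\bullet$ in prestacks. It is classical by part 1.

### 6.4. Smooth Artin stacks: part 3

Let $\{T_i\to X\}$ be a smooth atlas by affine schemes. We first show that $\coprod_i\mathcal L^1(T_i)\to\mathcal L^1(X)$ is an effective epimorphism. The argument adapts [H1, §3.2] and removes the hypothesis of an algebraisable diagonal made there.

A point of $\hat LX(A)$ is represented by a loop $x\in X(A((t)))$, an arc $\bar x\in X(\bar A[[t]])$, and an identification of the two over $\bar A((t))$. Here $\bar A=H^0A/\mathfrak n$ for some nilpotent ideal $\mathfrak n$.

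Pull the atlas back along $\bar x$, and take affine atlases of the resulting stacks. This gives a jointly surjective family of smooth affine $\bar A[[t]]$-schemes $W$, on each of which $\bar x$ lifts to some $T_i$. Their fibres at $t=0$ form a smooth cover of $\operatorname{Spec}\bar A$. Refine it by an étale cover $\{\bar A\to\bar A'\}$, which is the reduction of an étale cover $\{A\to A'\}$.

Each $W$ is smooth and affine. So an $\bar A'$-point of $W$ over $t=0$ extends, order by order, to an $\bar A'[[t]]$-point. Thus $\bar x$ lifts to some $T_i(\bar A'[[t]])$. By $(*)$, applied to $T_i\to X$ and $A'((t))\to\bar A'((t))$, the loop $x$ lifts compatibly. This gives the required point of $\hat LT_i(A')$.

The functor $\mathcal L^1$ preserves fibre products, because $L$, $L^+$, $(-)_{\rm dR}$ and stackification do. Therefore $\mathcal L^1(X)$ is the colimit, in stacks, of the simplicial object
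$$[p]\mapsto\coprod_{i_0,\dots,i_p}\mathcal L^1(T_{i_0}\times_X\cdots\times_XT_{i_p}).$$
If $X$ is smooth and $q$-geometric in the sense of [TV], these fibre products are smooth and $(q-1)$-geometric. Induction on $q$, starting from the affine case in part 1, proves part 3. ∎

## References

[B] E. Bouaziz, *Derived geometry and non-linear differential equations on the punctured disc*, arXiv:2202.06398.

[C] D. Calaque, *Lagrangian structures on mapping stacks and semi-classical TFTs*, arXiv:1306.3235.

[D] V. Drinfeld, *Infinite-dimensional vector bundles in algebraic geometry (an introduction)*, arXiv:math/0309155.

[GR] D. Gaitsgory, N. Rozenblyum, *DG indschemes*, arXiv:1108.1738.

[H1] B. Hennion, *Higher dimensional formal loop spaces*, arXiv:2010.10318.

[H2] B. Hennion, *Tate objects in stable $(\infty,1)$-categories*, arXiv:1606.05527.

[Ha] R. Hartshorne, *Local cohomology* (a seminar by A. Grothendieck), Lecture Notes in Math. 41, Springer, 1967.

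[He] A. Heleodoro, *Prestacks of Tate type*, arXiv:2010.08095.

[J] J.-P. Jouanolou, *Une suite exacte de Mayer–Vietoris en K-théorie algébrique*, in Lecture Notes in Math. 341, Springer, 1973.

[KV] M. Kapranov, E. Vasserot, *Vertex algebras and the formal loop space*, arXiv:math/0107143.

[N] A. Neeman, *The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel*, Ann. Sci. École Norm. Sup. 25 (1992).

[PT] T. Pantev, B. Toën, *Moduli of flat connections on smooth varieties*, arXiv:1905.12124.

[PTVV] T. Pantev, B. Toën, M. Vaquié, G. Vezzosi, *Shifted symplectic structures*, arXiv:1111.3209.

[St] The Stacks Project Authors, *The Stacks Project*.

[TV] B. Toën, G. Vezzosi, *Homotopical algebraic geometry II: geometric stacks and applications*, Mem. Amer. Math. Soc. 193 (2008).
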